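# Contraction with Sparse Correction: Approximate Max Flow in $m\log^{o(1)}n$ Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an undirected graph with $n$ vertices, $m$ edges and polynomial capacity ratios, we route any componentwise balanced demand at congestion at most $1+\varepsilon$ times optimal, and find a cut that certifies this. The expected time is
$$O(n)+m\,\varepsilon^{-2}\exp\!\big(O((\log\log\log n)^2)\big).$$
For fixed $\varepsilon$ the overhead over reading the input is smaller than every power of $\log n$. The best published overhead is $\log^5 n\log\log n$.

The algorithm contracts a random forest that preserves each cut only in expectation. Its potential function lets a small set of edges override the current flow. The overrides take care of the few cuts that would otherwise force tiny steps, and they can be optimized without scanning the graph. An averaging argument turns the guarantee in expectation into a flow that respects every capacity.

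## 1 Introduction

A fast algorithm for undirected maximum flow usually has two parts. It builds a congestion approximator, a family of cuts that estimates the congestion of every demand. It then runs a first-order method preconditioned by those cuts. Vaughn [Vau26] brought the total time down to $O(m\log^5 n\log\log n)$ for fixed accuracy.

A faster construction alone would not remove the logarithms. Hierarchical approximators have quality $\Omega(\log n)$ in the worst case [HMR26]. The standard analysis of the first-order method multiplies the quality by another $\log n$, the entropy of a distribution on the cuts. Each of the resulting iterations reads every edge.

We give an algorithm that reads the whole graph only $\log^{o(1)}n$ times for fixed accuracy. It still makes polylogarithmically many small steps, but nearly all of them touch a tiny fraction of the edges. A conventional approximator is used only to bracket the optimum and to handle residuals for which a polylogarithmic loss is harmless.

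### 1.1 Results

The capacities have *polynomial spread* if the largest is at most $m^{O(1)}$ times the smallest. A demand $b$ prescribes the net outflow at each vertex. Write $\operatorname{opt}(b)$ for the least congestion of a flow routing $b$, and $\delta_G(S)$ for the capacity of the cut $S$. Every cut gives the lower bound $\operatorname{opt}(b)\ge b(S)/\delta_G(S)$.

**Theorem 1 (Approximate maximum flow).** *Let $G$ be undirected with polynomial capacity spread, let $b\ne0$ sum to zero on each component, and let $0<\varepsilon\le1/2$. A Las Vegas algorithm returns a cut $S$ and a flow that routes $b$ exactly at congestion at most $(1+\varepsilon)\,b(S)/\delta_G(S)$. Its expected running time is*
$$O(n)+m\,\varepsilon^{-2}\exp\!\big(O((\log\log\log n)^2)\big).$$

Taking $b=\mathbf 1_s-\mathbf 1_t$ gives a $(1+\varepsilon)$-approximate maximum $s$–$t$ flow and minimum $s$–$t$ cut. The bound improves on [Vau26] whenever $\varepsilon\ge1/\log^3n$. It is not linear, its constants are large, and it does not cover arbitrary capacities.

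**Random contraction.** Let $F$ be a rooted forest on the vertices of $G$. Its edges need not belong to $G$. For a nonroot $v$, write $\operatorname{pa}(v)$ for its parent and $S_v$ for its descendants, including $v$. The *core* $G/F$ moves each endpoint to its root and discards loops. For vertex potentials $x$ put
$$\|x\|_G=\sum_{uv}c_{uv}|x_u-x_v|,\qquad \|x\|_{G,F}=\sum_{v\text{ nonroot}}\delta_G(S_v)\,|x_v-x_{\operatorname{pa}(v)}|+\|x\|_{G/F}.$$

**Theorem 2 (Random contraction).** *Let $G$ be connected and $16\le\chi\le\sqrt m$. In expected time $O(m\log\log\chi)$ we can sample a forest $F$ of depth $O(\chi)$ with at most $m/\chi$ roots, such that for every $x$*
$$\mathbb E\|x\|_{G,F}\le\kappa\|x\|_G,\qquad \kappa=\exp\!\big(O((\log\log\chi)^2)\big).$$

### 1.2 Prior work

**Approximate maximum flow.** Sherman [She13] and Kelner, Lee, Orecchia and Sidford [KLOS14] obtained almost-linear time for fixed accuracy. Peng [Pen16] reached $\widetilde O(m)$, and Sherman [She17] reached $\widetilde O(m/\varepsilon)$. Fleischmann, Li and Li [FLL26] gave the explicit bound $O(m\log^{12}n\log\log n+m\log^6n/\varepsilon)$. Vaughn [Vau26] improved it to
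$$O\big(m\log^5n\log\log n/\sqrt\varepsilon+m\log^3n\log\log n/\varepsilon\big).$$
We use his approximator as a black box on graphs with $m/\operatorname{polylog}n$ edges. Sublogarithmic overhead is known for Laplacian systems [JS21] and for global minimum cut and undirected shortest paths [GHM26].

**Contracting forests.** A forest hanging from a small core is a $j$-tree in the sense of Mądry [Mad10]. Following Räcke [Räc08], he builds distributions of them by multiplicative weights, and he moves overloaded edges into the core. His distortion is polylogarithmic in $n$. We use the same scheme with a local step based on the random partitions of [CKR04, FRT04]. Radii are proportional to the distance from the roots, as in [CKR04, LN05]. The distortion then depends only on $\chi$.

**Sparse first-order steps.** Softmax potentials on cut rows come from [She13]. Li and Saranurak [LS25] localized Sherman's method on unit-capacity graphs by ignoring small weights, and our sparse steps are in the same spirit. They are Frank–Wolfe steps [FW56]. Running cheap steps between expensive ones resembles gradient sliding [Lan16]. Our outer loop is a projection method of the kind surveyed in [BB96].

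### 1.3 Technical overview

Suppose $b$ can be routed at congestion one. We contract a forest with $\chi=\operatorname{polylog}n$ and sparsify its core. Call the forest edges and the sparsifier edges *virtual*. A *trial* finds a real flow whose residual demand can be routed on the virtual edges at small congestion $\theta$.

**Taking large steps.** A softmax that controls every virtual edge allows steps of size only about $\theta/\log n$. Steps of size about $\theta/\log\log n$ control all but a $1/\operatorname{polylog}n$ fraction. The exceptions matter, since they may include the minimum cut.

We therefore separate a *proposal* $p$ from the real flow $q$. The potential of $p$ is the best value attainable by a flow $q$ close to $p$ in $\ell_1$. It includes an exact penalty for the most congested virtual edge. When $p$ takes a large step, $q$ follows on most edges. It stays put on the edges that would disturb a nearly overloaded virtual edge. There are few of these, so the potential behaves like a smooth function of $p$ (Lemma 10).

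Optimizing over $q$ takes polylogarithmically many small steps. Each changes only the edges whose potential difference exceeds the price of leaving $p$. All these steps together cost $O(m)$.

**From one forest to every cut.** A residual that is small in one random forest may be large in $G$, because the forest badly overestimates some cuts. We never route the virtual flow. Instead we track the distance from our current point to an unknown solution, the *witness*.

A trial that moves far brings us closer to the witness. If most trials stay near, consider the average of their outputs over the random forest. Its residual is small on every cut by Theorem 2, so it yields a new and closer witness. We do not need to compute this average.

After $O(\log\log n)$ rounds some solution is close to our point on all but a few edges. We shrink the search box and repeat. When the box has radius $1/\operatorname{polylog}n$, one last sparse correction and a coarse router finish the flow.

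## 2 Preliminaries

**Flows and cuts.** We solve each component separately. Thus $G$ is connected and simple, and $n$ exceeds a large constant. Scale the least capacity to one. An edge has *class* $i$ if $2^i\le c_e<2^{i+1}$, so there are $O(\log n)$ classes.

Orient the edges and put $(Ax)_{uv}=c_{uv}(x_u-x_v)$. We measure flow relative to capacity. A vector $f$ routes the demand $A^\top f$ at congestion $\|f\|_\infty$. By duality,
$$\operatorname{opt}(b)\le\gamma\iff x^\top b\le\gamma\|x\|_G\ \text{ for all }x.\tag{1}$$

**Trees.** Take a rooted tree whose nodes include the vertices of $G$. An edge $a$ has a set $S_a$ of vertices below it and a denominator $C_a$. Its *row* is $(Rb)_a=b(S_a)/C_a$. The rows are *valid* if $C_a\ge\delta_G(S_a)$ for all $a$. Valid rows satisfy
$$\|RA^\top f\|_\infty\le\|f\|_\infty,\qquad \|AR^\top w\|_1\le\|w\|_1 .$$
Products by $R$ and $R^\top$, and all the capacities $\delta_G(S_a)$, can be computed in linear time [Vau26, §7.1].

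**Results that we use.**

- **(F1)** [Vau26, §6.1, §7.2] Let $H$ be connected with $h\le n^2$ edges and spread polynomial in $n$. In $O(h\log^8n)$ time, with probability $1-1/n$, we can build a tree with $O(h)$ nodes, height $O(\log n)$ and denominators $\delta_H(S_a)$. Any balanced $b$ can then be routed in $H$ in $O(h\log^5n)$ time at congestion at most $Q\|Rb\|_\infty$, where $Q=\log^3n$.
- **(F2)** [Vau26, §7.3] For $\chi\ge2$ there is a rooted spanning forest of edges of $G$ with $O(1+m/\chi)$ roots and depth at most $\chi$, whose edges satisfy $\delta_G(S_e)\le2\chi c_e$. The cited construction uses one sort, two Kruskal passes and a traversal. We run it on capacities rounded down to powers of two, which accounts for the factor two. With counting sort it takes $O(m\log^*n)$ time.
- **(F3)** [Vau26, §7.1] Given $y$ with $y^\top b>\|y\|_G$, we can find a cut with $b(S)>\delta_G(S)$ in $O(m)$ time.
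- **(F4)** [FHHP19] In an unweighted multigraph on at most $n$ vertices, keep each edge independently with probability $\min\{1,C\log^2n/\iota_e\}$ and weight it by the reciprocal. Here $\iota_e$ is any lower bound on the connectivity of its endpoints. With probability $1-O(1/n)$ every cut is preserved within a factor two. On $n'$ vertices and $m'$ edges, the indices of [NI92] are such lower bounds. They take $O(m'+n'\log n')$ time, and each index occurs fewer than $n'$ times.
- **(F5)** [FRT04] For a metric on $k$ points we can sample in $k^{O(1)}$ time a rooted tree on these points with expected stretch $O(\log k)$. Every point is within a constant times the diameter of the top. (Replace each internal node of the FRT tree by a leaf inherited from a child.)

**Conventions.** Arithmetic, exponentials, logarithms, rounding and drawing a uniform real take constant time. A routine with a worst-case time bound is aborted if it exceeds that bound. We write $z_+=\max\{z,0\}$.

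## 3 Random contraction

Fix $0<\tau\le10^{-3}$ and $k=\lceil\tau^{-2}\rceil$. In Sections 3.1 and 3.2, $G'$ has $n'$ vertices and $m'\le(k+1)n'$ edges. A prescribed set $Z_0$ meets each of its components.

### 3.1 A forest for one metric

**Lemma 3 (Local forest).** *Given lengths $\ell_e>0$, in $n'\tau^{-O(1)}$ time we can sample a forest whose roots include $Z_0$, a partition of the nonroots into clusters of fewer than $k$ vertices, and a path $P_v$ in $G'$ from each nonroot to its parent. The parent of $v$ is a root or lies in its cluster. Each edge is on at most $2k/\tau$ paths. The expected number of roots outside $Z_0$ is at most $3\tau n'$, and*
$$\mathbb E\sum_v\delta_{G'}(S_v)\,\ell(P_v)\le O(\log k)\sum_ec_e\ell_e .$$

*Proof.* *Choosing roots.* List the $k$ nearest vertices of each vertex, or its whole component if that is smaller. Dijkstra's algorithm needs only the shortest edges to $k$ distinct neighbors at each vertex. Sample each vertex with probability $\tau$.

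The root set $Z$ consists of $Z_0$, the sample, the vertices whose lists meet neither, and the vertices that occur in more than $k/\tau$ lists. Each of the last three sets has expected size at most $\tau n'$. Put $\rho(v)=\operatorname{dist}(v,Z)$, a 1-Lipschitz function. The list of a nonroot $v$ contains a nearest root and every vertex at distance less than $\rho(v)$.

*Forming clusters.* Draw $r$ uniformly from $[1/8,1/4]$ and give the nonroots independent random priorities. A nonroot $w$ *captures* the vertices within distance $r\rho(w)$. Each nonroot $v$ joins the first vertex that captures it. All such vertices are within $\rho(v)/3$ of $v$, so they are in its list.

The cluster of $w$ has fewer than $k$ vertices and diameter at most $\rho(w)/2$. Its vertices have $\rho$ between $3\rho(w)/4$ and $5\rho(w)/4$. Build the tree of (F5) on each cluster and attach its top to a nearest root. Let $P_v$ be a shortest path to the parent.

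Every vertex of $P_v$ except the last is at distance less than $\rho(v)$ from $v$. It is therefore a nonroot in the list of $v$. A nonroot occurs in at most $k/\tau$ lists, which gives the bound on paths per edge.

*Bounding the length.* The sum in the lemma charges each edge $e=uv$ its capacity times the length of the forest edges that separate its endpoints. If they share a cluster, this length has expectation $O(\log k)\ell_e$. Otherwise it is $O(\rho(u)+\rho(v))$, which is $O(\ell_e)$ unless $\ell_e<\rho(u)/10$.

In the remaining case, any $w$ that can capture $u$ or $v$ has $\operatorname{dist}(u,w)\le\rho(w)/4+\ell_e$. By the Lipschitz property, $\operatorname{dist}(u,w)<\rho(u)/2$ and $\rho(w)\ge\rho(u)/2$. So there are fewer than $k$ such vertices. Order them by the least $r$ at which they capture an endpoint.

The $j$th captures exactly one endpoint with probability at most $16\ell_e/\rho(u)$. Given $r$, it is the first to capture an endpoint with probability at most $1/j$. Hence $u$ and $v$ are separated with probability $O(\log k)\ell_e/\rho(u)$. ∎

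### 3.2 Averaging over metrics

**Lemma 4 (Sparse graphs).** *In $n'\tau^{-O(1)}$ time we can sample a forest $F$ of depth at most $k$ whose roots include $Z_0$. It has at most $5\tau n'$ other roots in expectation, and $\mathbb E\|x\|_{G',F}\le O(\log k)\|x\|_{G'}$ for every $x$.*

*Proof.* Choose $\kappa_1=O(\log k)$ at least the factor in Lemma 3, and so large that $m'e^{-\kappa_1}\cdot2k^2/\tau\le\tau n'$. Put $B=\lceil\kappa_1e^{2\kappa_1}\rceil=\tau^{-O(1)}$. Start with weights $z_e=1$ and run $B$ rounds. In each, apply Lemma 3 with $\ell_e=z_e/c_e$ and set
$$\operatorname{load}_e=\frac1{c_e}\sum_{v:\,e\in P_v}\delta_{G'}(S_v),\qquad z_e\gets z_e\Big(1+\frac{\min\{\operatorname{load}_e,B\}}B\Big).$$
In each round $\mathbb E\sum_e z_e\operatorname{load}_e\le\kappa_1\sum_e z_e$. Hence $\mathbb E\sum_e z_e\le m'e^{\kappa_1}$ throughout.

Call an edge *bad* in a round if its load exceeds $B$ there, or if its truncated load averages more than $4\kappa_1$ over all rounds. Since $z_e\ge1$, the expected number of the first kind is at most $\kappa_1m'e^{\kappa_1}/B\le m'e^{-\kappa_1}$. An edge of the second kind ends with $z_e\ge2^{4\kappa_1}\ge e^{2\kappa_1}$, so the same bound holds for these.

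Choose a round uniformly. In its forest, turn into roots all vertices of each cluster with a path through a bad edge. A bad edge creates at most $2k^2/\tau$ roots, so at most $2\tau n'$ are added in expectation. The sets $S_v$ in the other clusters do not change.

Every edge now has expected load at most $4\kappa_1$. The triangle inequality along the paths bounds the expected forest term of $\|x\|_{G',F}$ by $4\kappa_1\|x\|_{G'}$. The core term is at most the forest term plus $\|x\|_{G'}$. ∎

### 3.3 Dense cores and the proof of Theorem 2

Join all pairs of roots of $F$, and give every forest edge or joined pair $uv$ the length $|x_u-x_v|$. Write $D_F$ for the shortest-path metric. Then $\|x\|_{G,F}=\sum_{uv}c_{uv}D_F(u,v)$.

*Proof of Theorem 2.* *One contraction.* Let the current graph $\hat G$ be connected, with $n'\ge1/\tau$ vertices and at most $m$ edges. Merge parallel edges. An edge is *heavy* if it is among the $k$ largest at one of its endpoints, and *light* otherwise.

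At a vertex $v$ with more than $k$ edges, truncate the incident capacities at the $k$th largest. Write $\hat c_{v,e}$ for the results and $w_v$ for their sum. Each is at most $w_v/k$, and $w_v$ is at least the total light capacity at $v$.

Make each vertex a *hub* with probability $\tau$. If the edges from $v$ to hubs have truncated capacity at least $\tau w_v/2$, choose one of them in proportion to $\hat c_{v,e}$. Its other end is the *anchor* $v^*$. Otherwise put $v^*=v$. By Chebyshev's inequality this happens with probability at most $4/(\tau k)\le4\tau$. A given edge is chosen with probability at most $2\hat c_{v,e}/w_v$.

Let $G'$ consist of the heavy edges and the edges $vv^*$ of capacity $w_v$. It has at most $(k+1)n'$ edges, and $\mathbb E\|x\|_{G'}\le5\|x\|_{\hat G}$. Let $Z_0$ contain the hubs, the anchors and one arbitrary vertex. It meets every component of $G'$, because a component without an anchor has lost no edges. Apply Lemma 4.

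Anchors are roots, so a light edge $uv$ satisfies
$$D_F(u,v)\le D_F(u,u^*)+D_F(v,v^*)+|x_{u^*}-x_u|+|x_u-x_v|+|x_v-x_{v^*}|.$$
Summing gives $\|x\|_{\hat G,F}\le\|x\|_{G',F}+\|x\|_{G'}+\|x\|_{\hat G}$, so the expected distortion is $O(\log k)$.

The expected number of roots is at most $11\tau n'$. Repeat until there are at most $22\tau n'\le\sqrt\tau\,n'$. This conditioning at most doubles the distortion. The expected time is $O(m+n'\tau^{-c'})$ for a constant $c'\ge2$.

*Iterating.* While $\Delta=m/n'$ is below $\chi$, contract with $\tau=\min\{10^{-3},\Delta^{-1/c'}\}$ and continue on the core. (We may assume $m$ is large, so $n'\ge1/\tau$.) Each step takes $O(m)$ expected time and multiplies $\Delta$ by at least $\max\{30,\Delta^{1/(2c')}\}$. Thus there are $O(\log\log\chi)$ steps, and their depths sum to $O(\chi)$.

Output the union of the forests. Each step replaces the core term of the previous norm, multiplying its expectation by $O(\log\chi)$. The product of these factors is $\kappa$. ∎

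## 4 Routing through the core

### 4.1 A tree on the sparsified core

Let $F$ have $O(m/\chi)$ roots, where $\log^{12}n\le\chi\le\log^{O(1)}n$. Treat the class-$i$ edges of $G/F$ as an unweighted multigraph $G_i$. Sample it by (F4), capping the indices so that every probability is at least $1/\chi$. A retained edge $a$ has *multiplicity* $\omega_a\le\chi$, the reciprocal of its probability. Give it capacity $2^{i+2}\omega_a$. Let $H$ be the union over the classes and $A_H$ its matrix.

Apply (F1) to $H$ and hang $F$ from the resulting tree. Forest edges get denominators $\delta_G(S_v)$. Call the other rows *core rows*.

**Lemma 5 (Core).** *The construction takes $O(m)$ time and succeeds with probability $1-O(n^{-1/2})$. On success $H$ has $O((m/\chi)\log^4n)$ edges, the rows are valid for both $G$ and $H$, and $\|x\|_{G/F}\le\|x\|_H\le8\|x\|_{G/F}$.*

*Proof.* Each class contributes $O((m/\chi)\log^3n)$ edges in expectation, and a Chernoff bound controls the total. So (F1) costs $O(m)$. The factor-two guarantee in each class gives $\delta_{G/F}\le\delta_H\le8\delta_{G/F}$. Integrating over level sets gives the norm bounds. No edge of $H$ crosses a set $S_v$, so all rows are valid. ∎

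**Lemma 6 (Coarse router).** *In $O(m\log^*n)$ time, with probability $1-O(n^{-1/2})$, we can build a tree of depth at most $\log^{13}n$ with valid rows $R_0$. Any balanced $b$ can then be routed in $O(m)$ time at congestion at most $\log^{28}n\cdot\|R_0b\|_\infty$.*

*Proof.* Use the forest of (F2) with $\chi=\log^{12}n$. Sum $b$ over each forest component and route the sums in $H$ by (F1). The same amounts on the original edges have congestion at most $\gamma=4\chi Q\|R_0b\|_\infty$. Route the remainder on the forest. A forest edge $e$ carries at most $(\|R_0b\|_\infty+\gamma)\delta_G(S_e)$, and $\delta_G(S_e)\le2\chi c_e$. ∎

### 4.2 Avoiding a set of virtual edges

The *virtual edges* are the edges of $F$ and $H$. The multiplicity of the forest edge above $v$ is the number of edges of $G$ leaving $S_v$. If $F$ has depth $O(\chi)$, the total multiplicity is $\Omega=O(\chi m)$.

**Lemma 7 (Avoidance).** *Suppose Lemma 5 succeeds. For every set $X$ of virtual edges there is a set $U$ of at most $4\omega(X)$ edges of $G$ with the following property. Let $h$ vanish on $U$ and have congestion $\gamma$. Then the forest rows of $A^\top h$ vanish on $X$. Also, the sums of $A^\top h$ over the components of $F$ can be routed in $H\setminus X$ at congestion $2\gamma$.*

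*Proof.* For each forest edge in $X$, put the edges crossing its cut in $U$.

Next fix a class, with sample $H_i$. Start with one part containing all roots. Split a part whenever some cut of it has more than four times as many edges of $G_i$ as it has multiplicity in $H_i\setminus X$. At the end, add to $U$ the set $U_i$ of edges of $G_i$ between parts.

The multiplicity of $H_i\setminus X$ between parts is at most $|U_i|/4$. Summing the sparsifier guarantee over the parts gives $|U_i|\le2\omega(X\cap H_i)+|U_i|/2$. Hence $|U_i|\le4\omega(X\cap H_i)$.

The class-$i$ core edges used by $h$ stay within parts. Across any cut of a part they carry at most $\gamma2^{i+1}\cdot4$ times the multiplicity of $H_i\setminus X$ in that cut. This is $2\gamma$ times its capacity, so max-flow/min-cut gives the routing. ∎

## 5 Sparse corrections

### 5.1 Minimizing without scanning the graph

Fix a tree with $O(m)$ nodes and depth $D$, and a possibly empty graph $H$. Assume the rows $R$ are valid for $G$ and $H$. For flows $q$ on $G$ and $u$ on $H$, let
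$$\nu=\big(R(b-A^\top q-A_H^\top u),\ u\big).$$
Take a probability vector $\pi$, nonnegative coefficients, a budget $M\ge0$ and masses $1\le M_\circ\le\bar M$. Define
$$\Gamma(\nu)=\alpha\log\sum_i\pi_i\cosh(\lambda\nu_i)+\Big(\max_i\alpha_i|\nu_i|-\alpha'\Big)_+,\qquad \Pi(\zeta)=\frac{\zeta}{32\bar M}+\Big(\frac{(\zeta-M)_+}{M_\circ}\Big)^2,$$
$$\Phi(b,\beta,p)=\min\big\{\Gamma(\nu)+\Pi(\|q-p\|_1):\ \|q\|_\infty\le\beta,\ \|u\|_\infty\le1\big\}.$$

**Lemma 8 (Sparse minimization).** *Let $\|p\|_\infty\le\beta\le3$. Suppose $L\ge\log n$ bounds $\alpha$, $\lambda$, every $\alpha_i$, $\|Rb\|_\infty$, $\bar M/M_\circ$, $1/\xi$, and the length of the tree path of each edge of $H$. In time*
$$O(m)+L^{O(1)}\big(|E(H)|+D^2\bar M\big)$$
*we can find a feasible $(q,u)$ of value at most $\Phi(b,\beta,p)+2\xi$. We also find potentials $y$ and a vector $t$, obtained by clipping the entries of $Ay$ to a symmetric interval, such that for all $b',\beta',p'$*
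$$\Phi(b',\beta',p')\ge\Phi(b,\beta,p)-2\xi+y^\top(b'-b)-\langle t,p'-p\rangle-(\beta'-\beta)\|Ay-t\|_1.\tag{2}$$

*Proof.* Replace the second term of $\Gamma$ by a log-sum-exp of sharpness $O(\log n)/\xi$. The result satisfies $\Gamma\le\widetilde\Gamma\le\Gamma+\xi$. Its gradient has $\ell_1$ norm $L^{O(1)}$, and it is $L^{O(1)}$-smooth in $\ell_\infty$. We minimize $\widetilde\Gamma(\nu)+\Pi(\zeta)$ over $(q,u,\zeta)$ with $\zeta\ge\|q-p\|_1$, starting from $(p,0,0)$.

*One step.* Let $w$ be the gradient with respect to the rows. Put $y=R^\top w$ and $\mu=\Pi'(\zeta)\ge1/(32\bar M)$. Call an edge *active* if $|(Ay)_e|>\mu$. The linearized objective is minimized by
$$q'_e=\beta\operatorname{sign}(Ay)_e\ \text{ on active edges},\qquad q'_e=p_e\ \text{ elsewhere},$$
together with $\zeta'=\|q'-p\|_1$ and a sign vector $u'$. Since $\|Ay\|_1\le\|w\|_1$, only $L^{O(1)}\bar M$ edges are active. Thus $\zeta$ and $\zeta'$ are always $L^{O(1)}M_\circ$.

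The objective has second derivative $L^{O(1)}$ along the segment to $(q',u',\zeta')$. If the linearization drops by more than $\xi$ along it, a step of length $L^{-O(1)}$ lowers the objective by $L^{-O(1)}$. The objective is nonnegative and starts at $L^{O(1)}$. After $L^{O(1)}$ steps the drop is at most $\xi$, and we stop. Convexity gives the claimed value.

*The lower bound.* Let $t$ clip $Ay$ to $[-\mu,\mu]$. For any $p'$ and any $\|q'\|_\infty\le\beta'$,
$$-\langle Ay,q'\rangle+\mu\|q'-p'\|_1\ge-\langle t,p'\rangle-\beta'\|Ay-t\|_1 .$$
For $(\beta,p)$, the minimizer above attains equality. The linearization lies below the smoothed objective and depends on $b'$ only through $y^\top b'$. The stopping rule and the smoothing each lose $\xi$, which gives (2).

*Finding the active edges.* We have $(Ay)_e=\sum_a\pm c_ew_a/C_a$, summed over the tree path of $e$. Split $w$ into the contributions of the two terms of $\widetilde\Gamma$. If $e$ is active, one contribution $w'$ and one row $a$ on its path satisfy
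$$c_e|w'_a|/C_a>\mu/(4D).$$
By validity, at most $4D|w'_a|/\mu$ edges crossing $S_a$ satisfy this. Testing only the class of $e$ at most doubles the count. So there are $L^{O(1)}D\bar M$ candidates in all.

Each $w'_a$ is a function of one row divided by a common normalizer. Keep the normalizer, and keep the absolute numerators in a heap. This lets us list the rows with $|w'_a|>\mu/(4D)$.

To list crossing edges, radix-sort the edge endpoints by class and preorder position. Build a segment tree storing the least and greatest position of the opposite endpoint. A subtree is an interval of positions. Its crossing edges in one class can therefore be reported in $O(\log n)$ time each, after $O(\log n)$ time for the query.

All these structures take $O(m)$ time to build. A step tests the candidates and updates the rows on the tree paths of $H$ and of the support of $q-p$. This takes $L^{O(1)}(|E(H)|+D^2\bar M)$ time. One final pass computes $y$ and $t$. ∎

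### 5.2 The potential of a proposal

From now on $\chi=\log^cn$, and $\kappa$ is the distortion in Theorem 2. Thus $\kappa=\exp(O((\log\log\log n)^2))$. We take $M_\circ=m/\chi^4$ and $\bar M=M_\circ(\log\log n)^{O(1)}$.

Sample $F$, apply Lemma 5, and suppose it succeeds. Choose
$$\log^{-40}n\le\theta\le1/6,\qquad \theta\le s\le\min\{1,\theta\log^{11}n\},\qquad \lambda=8\log\chi/\theta .$$
For a large constant $C$, set
$$K=\Big\lceil C(s/\theta)^2\big(\log\chi+(\bar M/M_\circ)^2\big)\Big\rceil,\qquad \xi=\frac1{64K}.$$

Each virtual edge $a$ has an entry $\nu_a$, which is its row or its flow in $u$. Let $W(\nu)$ be the maximum of $|\nu_a|$ over virtual edges and of $Q|\nu_a|$ over core rows. Use
$$\Gamma(\nu)=\frac1{\lambda\theta}\log\sum_{a\text{ virtual}}\frac{\omega_a}\Omega\cosh(\lambda\nu_a)+\Big(\frac{W(\nu)}\theta-4\Big)_+ .$$
Fix $\beta\le2$, a budget $M\le\bar M-2M_\circ$, and a demand with $\operatorname{opt}(b)\le\log^{28}n$. For $0\le\sigma\le1$ write
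$$\Phi_\sigma(p)=\Phi(\sigma b,\ \sigma\beta+\theta,\ p),\quad\text{with budget }\sigma M .$$

Lemma 8 applies with $L=\log^{50}n$, whatever the constant $c$ is. We now fix $c\ge13$ so large that
$$L^{O(1)}\big((m/\chi)\log^4n+\chi^2\bar M\big)=O(m).$$
Every call to Lemma 8 then takes $O(m)$ time.

**Lemma 9 (Small potential).** *If $\Phi_\sigma(p)\le2$, a minimizer satisfies $\|q-p\|_1\le\sigma M+2M_\circ$ and*
$$x^\top(\sigma b-A^\top q)\le96\,\theta\,\|x\|_{G,F}\quad\text{for all }x.$$

*Proof.* All terms are nonnegative. This gives the mass bound and $W\le6\theta$. Put $r=\sigma b-A^\top q$, and let $\bar r$ hold its sums over the components of $F$, placed at the roots. Then
$$x^\top r=\sum_v(x_v-x_{\operatorname{pa}(v)})\,r(S_v)+x^\top\bar r .$$
The forest rows give $|r(S_v)|\le6\theta\,\delta_G(S_v)$. The core rows of $\bar r-A_H^\top u$ are at most $6\theta/Q$, and $\|u\|_\infty\le6\theta$. By (F1), $\bar r$ can be routed in $H$ at congestion $12\theta$. Hence $x^\top\bar r\le12\theta\|x\|_H\le96\theta\|x\|_{G/F}$. ∎

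### 5.3 Large steps

The function $\Gamma$ contains an exact maximum, but the following bound has no $\log n$ in its step size.

**Lemma 10 (One step).** *Suppose $\Phi_\sigma(p)\le2$ and $\|p\|_\infty\le\sigma\beta$. Let $t$ be returned by Lemma 8 at $p$. For every $h$ with $\|h\|_\infty\le\gamma:=4s/K$,*
$$\Phi_\sigma(p+h)\le\Phi_\sigma(p)-\langle t,h\rangle+\frac1{16K}.$$

*Proof.* By (2), $\Phi_\sigma(p-h)\ge\Phi_\sigma(p)+\langle t,h\rangle-1/(32K)$. So it suffices to prove
$$\Phi_\sigma(p+h)+\Phi_\sigma(p-h)\le2\Phi_\sigma(p)+\frac1{32K}.\tag{3}$$
Take a minimizer $(q,u)$ at $p$. The choice of $K$ ensures $\gamma\le\theta M_\circ/(2\bar M)\le\theta/2$.

*Edges that stay put.* Let $X$ contain the virtual edges with $|\nu_a|>3\theta$. The first term of $\Gamma$ is at most two, so
$$\omega(X)\le2\Omega e^{-\lambda\theta}=O(M_\circ/\chi^3).$$
Take $U$ from Lemma 7. Let $U'$ contain the edges with $|q_e-p_e|\ge\theta/2$. By Lemma 9, $|U'|\le2\bar M/\theta$.

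Let $h'$ equal $h$ outside $U\cup U'$ and zero on it. Let $h_H$ be the flow in $H\setminus X$ that Lemma 7 gives for $h'$. At $p\pm h$ we use
$$(q\pm h',\ u\mp h_H).$$
A changed entry of $q$ has magnitude at most $\sigma\beta+\theta/2+\gamma\le\sigma\beta+\theta$. A changed entry of $u$ has magnitude at most $4\theta$. Both pairs are therefore feasible.

*The virtual edges.* The core rows and the entries on $X$ do not change. Every other entry moves by at most $2\gamma$ and remains at most $4\theta$ in magnitude. So the second term of $\Gamma$ is unchanged. The two perturbations of $\nu$ are opposite, and the first term has second difference at most
$$(\lambda/\theta)(2\gamma)^2=32(\gamma/\theta)^2\log\chi .$$

*The mass.* Put $\zeta=\|q-p\|_1$. On $U'$ the sign of $q-p$ does not change. Hence the two new masses are at most $\zeta\pm\zeta_1+\gamma|U|$, where $|\zeta_1|\le\gamma|U'|\le M_\circ$. They are at most $\sigma M+4M_\circ$, and up to that value $\Pi'\le9/M_\circ$. The second difference of $\Pi$ is thus at most
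$$\frac{2\zeta_1^2}{M_\circ^2}+\frac{18\gamma|U|}{M_\circ}=O\Big(\frac{\gamma^2\bar M^2}{\theta^2M_\circ^2}+\frac\gamma{\chi^3}\Big).$$
For large $C$ and $n$, the two second differences sum to at most $1/(32K)$. This proves (3). ∎

## 6 Approximate maximum flow

Until the last step of Section 6.5 assume $\varepsilon\ge\log^{-10}n$.

### 6.1 Witnesses and trials

The state consists of a box $\mathcal G=f^0+[-s,s]^E$, a point $f\in\mathcal G$, and numbers $d,\eta,\beta,M$. It satisfies $\eta\le s$ and $\|f^0\|_\infty+s+\eta\le\beta$. A *witness* is a flow $q^*=g^*+w^*+z^*$ routing $b$ with
$$\|q^*\|_\infty\le\beta,\qquad g^*\in\mathcal G,\qquad \|g^*-f\|_2^2\le d,\qquad \|w^*\|_\infty\le\eta,\qquad \|z^*\|_1\le M .$$
The algorithm maintains the existence of a witness without knowing one.

> **Algorithm 1: Trial**
> 1. Sample a fresh forest and apply Lemma 5. Put $p_0=0$.
> 2. For $j=0,\dots,K-1$:
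>    - (a) Apply Lemma 8 to $\Phi_{j/K}(p_j)$ to obtain $t_j$.
>    - (b) Let $g_{j+1}$ maximize $\langle t_j,g\rangle-\|g-f\|_2^2/d$ over $\mathcal G$. Put $w_{j+1}=\eta\operatorname{sign}(t_j)$.
>    - (c) Set $p_{j+1}=p_j+(g_{j+1}+w_{j+1})/K$.
> 3. Return the average $g^+$ of $g_1,\dots,g_K$.

Step (b) clips $f+dt_j/2$ to the box. A trial therefore takes $O(mK)$ expected time.

**Lemma 11 (Trial).** *Suppose Lemma 5 succeeds and a witness exists. Then $\Phi_1(p_K)\le2$, and every witness satisfies*
$$\|g^+-f\|_2^2+\|g^+-g^*\|_2^2\le\tfrac98d .$$

*Proof.* Put $p^*=g^*+w^*$. Adding $q^*/K$ to a minimizer routes the extra demand $b/K$ and leaves $\nu$ unchanged. It raises the mass by at most $M/K$, which is also the increase in the budget. Hence for all $\sigma$ and $p$,
$$\Phi_{\sigma+1/K}(p+p^*/K)\le\Phi_\sigma(p)+\frac1{32K}.$$

Write $\Phi^j=\Phi_{j/K}(p_j)$, so $\Phi^0=0$. Suppose $\Phi^j\le2$. We have $\|p_j\|_\infty\le j\beta/K$, and $h=(g_{j+1}+w_{j+1}-p^*)/K$ has entries at most $4s/K$ in magnitude. Apply the last display at $p_j+h$, and then Lemma 10:
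$$\Phi^{j+1}\le\Phi^j-\langle t_j,h\rangle+\frac1{8K}.$$
The choice of $w_{j+1}$ gives $\langle t_j,w_{j+1}-w^*\rangle\ge0$. Strong concavity in step (b) gives
$$\langle t_j,g_{j+1}-g^*\rangle\ge\big(\|g_{j+1}-f\|_2^2+\|g_{j+1}-g^*\|_2^2-\|g^*-f\|_2^2\big)/d .$$
Summing over the steps so far,
$$\Phi^{j+1}+\frac1{Kd}\sum_{i\le j+1}\big(\|g_i-f\|_2^2+\|g_i-g^*\|_2^2\big)\le\frac98 .$$
This maintains the induction. At $j+1=K$, Jensen's inequality gives the claim. ∎

### 6.2 Moving the point or replacing the witness

A *round* runs $\lceil\log\log n\rceil$ independent trials. If one has $\|g^+-f\|_2^2>d/4$, replace $f$ by its output. In either case, update
$$d\gets\tfrac78d,\qquad \eta\gets\eta+200\kappa\theta,\qquad \beta\gets\beta+200\kappa\theta,\qquad M\gets M+2M_\circ .$$

**Lemma 12 (Round).** *If a witness exists before a round, then one exists after it, except with probability $O(\log^{-1/2}n)$.*

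*Proof.* Lemma 5 succeeds in all the trials except with probability $o(\log^{-1/2}n)$. If $f$ is then replaced, Lemma 11 shows that the old witness has $\|g^*-g^+\|_2^2\le7d/8$.

It remains to justify keeping $f$. Let $\mathcal E$ be the event that a single trial succeeds and has $\|g^+-f\|_2^2\le d/4$. If $\Pr[\mathcal E]<1/2$, all the trials fall in $\mathcal E$ with probability at most $2^{-\log\log n}$. So assume $\Pr[\mathcal E]\ge1/2$.

For each outcome in $\mathcal E$, let $q$ be a minimizer for $\Phi_1(p_K)$ and put $w=p_K-g^+$. Let $\bar q,\bar g,\bar w$ be the expectations of $q,g^+,w$ conditional on $\mathcal E$. Lemma 9 and Theorem 2 give, for every $x$,
$$x^\top(b-A^\top\bar q)\le96\theta\,\mathbb E\big[\|x\|_{G,F}\mid\mathcal E\big]\le192\kappa\theta\|x\|_G .$$
By (1), $b-A^\top\bar q=A^\top w'$ for some $w'$ with $\|w'\|_\infty\le192\kappa\theta$. Take
$$q^*=\bar q+w',\qquad g^*=\bar g,\qquad w^*=\bar w+w',\qquad z^*=\bar q-\bar g-\bar w .$$
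Convexity gives $\bar g\in\mathcal G$, $\|\bar g-f\|_2^2\le d/4$, $\|\bar w\|_\infty\le\eta$ and $\|\bar q\|_\infty\le\beta+\theta$. With Lemma 9 it also gives $\|z^*\|_1\le M+2M_\circ$. This is a witness for the new state. ∎

### 6.3 Shrinking the box

**Proposition 13 (Routing a feasible demand).** *Suppose the router of Lemma 6 is available. In expected time $m\varepsilon^{-2}\kappa^2(\log\log n)^{O(1)}$ we can run a procedure with the following guarantee. If $\operatorname{opt}(b)\le1$, it routes $b$ exactly at congestion at most $1+\varepsilon/5$, except with probability $O(\log^{-1/3}n)$.*

*Proof.* Put $J=\lceil2+28\log_2\log n\rceil$ and $s_0=1$, and put $s_j=\varepsilon2^{-j}/10$ for $1\le j\le J$. Choose $N=O(\log\log n)$ with $(7/8)^Nm\le s_JM_\circ$. Set $\bar M=4JNM_\circ$.

*Stages.* Start with $f=0$, $\beta=1$ and $M=0$. Stage $j=0,\dots,J-1$ sets
$$f^0=f,\qquad s=s_j,\qquad d=m,\qquad \eta=0,\qquad \theta=\frac{s'}{400\kappa N},\qquad\text{where }s'=s_{j+1},$$
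and runs $N$ rounds. These parameters meet the conditions of Section 5.2. An optimal flow is a witness at the start of stage zero.

At the end of a stage $\eta=s'/2$ and $d\le s'M_\circ$. Since $(|z|-s'/2)_+\le z^2/(2s')$, the witness satisfies
$$\sum_e\big(|q^*_e-f_e|-s'\big)_+\le\|z^*\|_1+\frac d{2s'}\le M+M_\circ .$$
Redefine $g^*$ by clipping $q^*$ to $f+[-s',s']^E$. Put $w^*=0$ and $z^*=q^*-g^*$. After increasing $M$ by $M_\circ$ and $\beta$ by $s'$, this is a witness for the next stage.

Throughout, $M\le J(2N+1)M_\circ\le\bar M-2M_\circ$ and $\beta\le1+\frac32\sum_{j\ge1}s_j\le1+0.15\varepsilon$. By Lemma 12, all $JN$ rounds keep a witness except with probability $O(\log^{-1/3}n)$.

*The last correction.* After the last stage, apply Lemma 8 to the tree of Lemma 6. Take $H$ empty, $\Gamma(\nu)=\|\nu\|_\infty/s_J$, $p=f$ and $\xi=1/4$, with the current $\beta$ and $M$.

The flow $f+z^*$ lies between $f$ and $q^*$ in each coordinate, so it is feasible. Its residual is $A^\top(g^*-f)$, whose rows are at most $s_J$. Its value is therefore at most $1+1/32$. The call returns $q$ with
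$$\|q\|_\infty\le\beta,\qquad \|R_0(b-A^\top q)\|_\infty\le2s_J .$$
Lemma 6 routes this residual at congestion at most $2s_J\log^{28}n\le\varepsilon/20$. Adding the two flows gives the result.

*Work.* There are $O((\log\log n)^3)$ trials. Each has $s/\theta=O(\kappa N/\varepsilon)$, and so $K=\varepsilon^{-2}\kappa^2(\log\log n)^{O(1)}$. ∎

### 6.4 Finding a cut

**Lemma 14 (Certificate).** *Suppose $1+\varepsilon/2\le\operatorname{opt}(b)\le2$. Within the time bound of Proposition 13, we find a cut with $b(S)>\delta_G(S)$ with probability at least $1/2-o(1)$.*

*Proof.* Take $s=\beta=1$, $M=0$ and $\theta=\varepsilon/(400\kappa)$. Run a trial with the update $p_{j+1}=p_j+\operatorname{sign}(t_j)/K$, and make one extra call to Lemma 8 at $j=K$. If any returned potential has $y_j^\top b>\|y_j\|_G$, apply (F3).

Suppose none does, and Lemma 5 succeeded. Put $p^*=\operatorname{sign}(Ay_{j+1})$. Then
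$$\langle t_{j+1},p^*\rangle+\|Ay_{j+1}-t_{j+1}\|_1=\|y_{j+1}\|_G\ge y_{j+1}^\top b .$$
Inequality (2) for call $j+1$ therefore gives $\Phi^{j+1}\le\Phi_{j/K}(p_{j+1}-p^*/K)+2\xi$. The argument on the right is $p_j+h$, where $h=(\operatorname{sign}(t_j)-p^*)/K$ and $\langle t_j,h\rangle\ge0$. By induction with Lemma 10, $\Phi^K\le1/8$.

Apply Lemma 9 to the indicator of an optimal cut $S$. It gives
$$b(S)\le(1+\theta)\delta_G(S)+96\theta\|\mathbf 1_S\|_{G,F}.$$
With probability at least $1/2$ we have $\|\mathbf 1_S\|_{G,F}\le2\kappa\delta_G(S)$. Then $\operatorname{opt}(b)\le1+193\kappa\theta<1+\varepsilon/2$, a contradiction. ∎

### 6.5 Proof of the flow theorem

*Proof of Theorem 1.* Build the router of Lemma 6. It places $\operatorname{opt}(b)$ between $\|R_0b\|_\infty$ and $\log^{28}n$ times that value. Cover this range by a geometric grid of ratio $1+\varepsilon/20$ and run a binary search. A guess $\varrho$ passes if Proposition 13 routes $b/\varrho$ at congestion at most $1+\varepsilon/5$.

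There are $O(\log\log n)$ guesses. With probability $1-o(1)$, every tested guess that is at least $\operatorname{opt}(b)$ passes. We then hold a flow routing $b$ at congestion
$$\varrho^*\le(1+\varepsilon/5)(1+\varepsilon/20)\operatorname{opt}(b)\le(1+\varepsilon/3)\operatorname{opt}(b).$$
The demand $(1+\varepsilon)b/\varrho^*$ has optimum between $1+\varepsilon/2$ and $1+\varepsilon$. Lemma 14 finds a cut with $\varrho^*<(1+\varepsilon)\,b(S)/\delta_G(S)$ with probability at least $1/2-o(1)$.

Check the flow and the cut in $O(m)$ time, and start again if the check fails. The expected number of attempts is constant. Each takes expected time $m\varepsilon^{-2}\kappa^2(\log\log n)^{O(1)}$, which is the stated bound.

For $\varepsilon<\log^{-10}n$, the algorithm of [Vau26, §8.1] returns such a flow and cut with high probability. Its time, quoted in Section 1.2, is $O(m/\varepsilon^2)$ in this range. We check and repeat it in the same way. ∎

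## AI methodology

This paper was written by an AI model. Its proofs have not been checked by a person or by a proof assistant.
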